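\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{example}[subsection]{Example}

\def\R{\mathbb R}\def\C{\mathbb C}\def\inv{^{-1}}
\def\lie#1{\mathfrak{#1}}
\def\lien{\lie n}\def\liea{\lie a}\def\lieg{\lie g}
\def\lief{\lie f}\def\lieq{\lie q}\def\liep{\lie p}
\def\cH{\mathcal H}\def\cE{\mathcal E}\def\cA{\mathcal A}\def\cL{\mathcal L}
\def\Ric{\operatorname{Ric}}\def\tr{\operatorname{tr}}\def\Id{\operatorname{Id}}
\def\ad{\operatorname{ad}}\def\Div{\operatorname{div}}\def\av{\operatorname{av}}
\def\Hess{\operatorname{Hess}}\def\Iso{\operatorname{Iso}}
\def\GL{\operatorname{GL}}\def\gr{\operatorname{gr}}

\title{The gradient map and the splitting of Einstein manifolds}
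\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study Einstein manifolds of negative scalar curvature, and more generally expanding Ricci solitons, with cocompact isometry group. If a connected group acts cocompactly, we show that the manifold is the Riemannian product of a compact Einstein manifold and a solvable Lie group. In the Einstein case this is the splitting conjecture of B\"ohm and Lafuente. A structure theorem is proved for disconnected groups. There are applications to universal covers and to bounded domains.
\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a connected Riemannian manifold and let $G$ be a connected Lie group which acts properly and isometrically on $M$. If $K$ is a maximal compact subgroup of $G$, then there is a global slice, that is, a $K$-stable submanifold $B$ such that $G\times^KB\to M$ is a diffeomorphism \cite{Abels}. For a class of proper actions of real reductive groups on K\"ahler spaces, Heinzner and Schwarz \cite{HS} obtain a global slice as the zero fiber of the $\liep$-component of the moment map, now called the gradient map. We use the gradient map to determine the metric on $G\times^KB$ when $M/G$ is compact and $g$ is an \emph{expanding Ricci soliton}. By this we mean that
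\begin{equation}\label{soliton}
\Ric+g=\tfrac12\cL_Vg
\end{equation}
for some vector field $V$. The case $V=0$ is that of Einstein metrics of negative scalar curvature. The basic noncompact examples are the \emph{solvsolitons}. These are the simply connected solvable Lie groups with a left invariant metric such that $\Ric+\Id$ is a derivation.

\begin{theorem}\label{intro splitting}
(Theorem~\ref{splitting}) Let $M$ be an expanding Ricci soliton and let $G$ be a connected Lie group acting properly and isometrically with $M/G$ compact.
\begin{enumerate}
\item $M$ is isometric to a Riemannian product $S\times B$, where $S$ is a solvsoliton and $B$ is compact with $\Ric_B=-g_B$. If $M$ is Einstein, so is $S$.
\item $G$ acts trivially on $B$ and $S\simeq G/K$. Thus $B$ is a global slice.
\end{enumerate}
\end{theorem}

For disconnected groups the product may be twisted, as follows. Let $N$ be a simply connected nilpotent Lie group, let $D$ be a derivation of its Lie algebra $\lien$, and let $\liea$ be a commutative Lie algebra of derivations which commute with $D$. For an inner product $h$ on $\lien$ let $\Ric_h$ denote the Ricci endomorphism of the corresponding left invariant metric. Set
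\[
\cE:=\{h;\ D\text{ and all }a\in\liea\text{ are $h$-symmetric, and }\Ric_h=D-\Id\}.
\]
If $\cE$ is not empty, it is a Riemannian symmetric space (Lemma~\ref{zero fiber}). Every $h\in\cE$ defines a solvsoliton metric $s_h$ on $S:=N\rtimes\liea$, for which $\liea\perp\lien$ and $|a|^2=\tr a^2$ \cite{LauretSol}. These metrics are isometric to each other.

\begin{theorem}\label{intro structure}
Let $M$ be a simply connected expanding Ricci soliton such that $M/\Iso(M)$ is compact.
\begin{enumerate}
\item (Theorem~\ref{structure}) There are $S$ and $\cE$ as above, a complete Riemannian manifold $B$ and a map $h\colon B\to\cE$ such that $M\simeq S\times B$ and $g=s_{h(b)}+g_B$. Moreover,
\begin{enumerate}
\item the orbits of $\Iso(M)^0$ are the fibers $S\times\{b\}$,
\item $h$ is harmonic, $dh$ is orthogonal to $\liea$, and $\Ric_B=-g_B+h^*g_{\cE}$.
\end{enumerate}
\item (Proposition~\ref{Einstein fibers}) If $M$ is Einstein, then so are the fibers.
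\end{enumerate}
\end{theorem}

Conversely, every pair $(B,h)$ satisfying (1b) gives an expanding Ricci soliton (Example~\ref{models}). So Theorem~\ref{intro structure} reduces the description of all cocompact expanding solitons to that of solvsolitons and of such pairs. We also obtain the following consequences.

\begin{theorem}\label{intro applications}
\begin{enumerate}
\item (Corollary~\ref{cover}) The universal cover of a compact Einstein manifold of negative scalar curvature is the Riemannian product of a symmetric space of noncompact type and a manifold with discrete isometry group.
\item (Corollary~\ref{domain}) A bounded domain in $\C^n$ on which a connected group of biholomorphisms acts cocompactly is homogeneous.
\end{enumerate}
\end{theorem}

In all of these statements either factor may be a point.

The closest earlier work is due to B\"ohm and Lafuente. For transitive actions, Theorem~\ref{intro splitting} is the Alekseevskii conjecture together with its version for solitons, which they proved in \cite{BLsym}, building on \cite{Heber, LauretStd}. They conjectured the Einstein case of Theorem~\ref{intro splitting} and proved it for unimodular $G$ \cite{BLuni}. There $S$ is a symmetric space, so that no other Einstein solvmanifold occurs. For a connected nonunimodular group acting on an Einstein manifold with one orbit type, it is shown in \cite{BLsym} that the nilradical acts polarly and that its orbits are nilsolitons. Solitons with abelian or nilpotent symmetry over a compact base were related to the equations in Theorem~\ref{intro structure}(1b), under additional hypotheses, by Lott \cite{Lott} and by Lafuente and Thompson \cite{LT}. The latter paper contains inhomogeneous examples. Theorem~\ref{intro applications}(1) is close to the result of \cite{BLuni}. It is due to Nadel \cite{Nadel} and Frankel \cite{Frankel} for K\"ahler--Einstein metrics, and it is in \cite{BLsym} for locally homogeneous metrics.

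We assume neither unimodularity nor any condition on orbit types, and we do not use the homogeneous case. In particular, we obtain a new and short proof of the Alekseevskii conjecture.

The proof has two parts. First we pass to a suitable cocompact subgroup with nilradical $N$ and show that the $N$-orbits are zeroes of a shifted gradient map (Theorem~\ref{nilradical}). Here we take from \cite{LauretStd} the estimate for $\Ric_h$, and from \cite{BLimm, BLsym} the weighted volume of the orbits and the use of a stationary density on $M/N$. We combine these with the weighted Bianchi identity which underlies the entropy formulas of \cite{Perelman, FIN}. The result is a single sum of nonnegative terms with average zero, valid for all $V$. In the second part we show that the remaining Killing fields are parallel on $M/N$ (Proposition~\ref{parallel}). The new point is that each of them has an associated harmonic function, and a sharp gradient estimate for this function gives the sign needed in Bochner's formula.

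\section{The gradient map}

Let $\lien$ be a finite dimensional real vector space and $\cH$ the set of inner products on $\lien$. Each $h\in\cH$ gives a Cartan decomposition $\GL(\lien)=\operatorname{O}(h)\exp\liep_h$, where $\liep_h$ is the space of $h$-symmetric endomorphisms. We identify $T_h\cH$ with $\liep_h$. The velocity of a curve $h_t$ is then the endomorphism $L_t$ with $\dot h_t=2h_t(L_t\cdot,\cdot)$. With the metric $\langle L,L'\rangle=\tr LL'$ the space $\cH$ is symmetric. Its geodesics are the curves $(e^{tL})^*h$, and the acceleration of a curve with velocity $L_t$ is $\dot L_t$.

For a tensor $z$ over $\lien$ the gradient map $\mu_h(z)\in\liep_h$ is defined by $\langle\mu_h(z),L\rangle=\langle L\cdot z,z\rangle_h$. For a subspace $\lie j\subset\lien$ with a fixed basis $x_1,\dots,x_k$ we set $u_{\lie j}(h):=\log|x_1\wedge\dots\wedge x_k|_h$. We write $u$ for $u_{\lien}$.

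\begin{lemma}\label{convex}
\begin{enumerate}
\item The function $h\mapsto\frac12|z|_h^2$ has gradient $\mu_h(z)$, and its Hessian in the direction $L$ is $2|L\cdot z|_h^2$.
\item The function $u_{\lie j}$ is convex and its gradient is the orthogonal projection onto $\lie j$. We have $\Hess u_{\lie j}(L,L)=0$ if and only if $L\lie j\subset\lie j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Decompose $z=\sum z_\lambda$ into eigenvectors of $L$. Along the geodesic $(e^{tL})^*h$ we have $|z|^2=\sum e^{2t\lambda}|z_\lambda|_h^2$, which gives (1). The logarithm of this sum is convex, and its second derivative vanishes exactly when $z$ is an eigenvector. For $z=x_1\wedge\dots\wedge x_k$ we obtain (2).
\end{proof}

From now on $\lien$ is a nilpotent Lie algebra with bracket $\nu\in\lien^*\otimes\lien^*\otimes\lien$. Note that $L\cdot\nu=0$ if and only if $L$ is a derivation. Let $c_{ij}^k$ be the structure constants in an $h$-orthonormal eigenbasis of $L\in\liep_h$, with eigenvalues $l_i$. The formula for the Ricci tensor \cite[7.38]{Besse} gives
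\begin{equation}\label{Ricci is gradient map}
\langle\Ric_h,L\rangle=\tfrac14\sum_{i,j,k}(c_{ij}^k)^2(l_k-l_i-l_j).
\end{equation}
Thus $\Ric_h=\frac14\mu_h(\nu)$, as was observed by Lauret, and $\Ric_h$ is the gradient of $\frac18|\nu|_h^2$.

\begin{lemma}\label{zero fiber}
Let $D$, $\liea$ and $\cE\ne\emptyset$ be as in the introduction. The automorphisms of $\lien$ which commute with $D$ and $\liea$ act transitively on $\cE$, and $\cE$ is totally geodesic in $\cH$. Its tangent vectors are derivations which commute with $D$ and $\liea$.
\end{lemma}

\begin{proof}
Fix $h\in\cE$. The centralizer $C=K\exp\liep$ of $D$ and $\liea$ in $\GL(\lien)$ is a compatible subgroup of its complexification in the sense of \cite{HS}. Since $D-\Id$ is central, the $\liep$-component of $\frac14\mu_h-(D-\Id)$ is again a gradient map for $C$. Its zero fiber $\mathcal M$ contains $\nu$. By \cite[Theorem 1.1(2)]{HS} we have $C\cdot\nu\cap\mathcal M=K\cdot\nu$ and $C_\nu=K_\nu\exp\liep_\nu$. Any element of $\cE$ is of the form $\varphi^*h$ with $\varphi\in C$ and $\varphi\cdot\nu\in\mathcal M$. Hence $\varphi\in KC_\nu$, and $\cE=\{(e^L)^*h;\ L\in\liep_\nu\}$ is the $C_\nu$-orbit of $h$.
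\end{proof}

\section{The optimal filtration}

The next proposition is essentially known \cite{LauretStd, BLimm}. The filtration in it is the one attached to the stratum of $\nu$ in the sense of \cite{Kempf, HSS}. We give a direct proof.

\begin{proposition}\label{weight}
There is a smooth convex function $w\colon\cH\to\R$ whose gradient $D_h$ has the following properties.
\begin{enumerate}
\item $D_h$ is positive definite, and $\tr D_h^2=\tr D_h=:\sigma$ is independent of $h$.
\item $w(\varphi^*h)=w(h)+\log|\det\varphi|$ for every automorphism $\varphi$ of $\lien$. In particular, $\tr(D_h\delta)=\tr\delta$ for every derivation $\delta$.
\item $\langle\Ric_h,D_h\rangle\ge0$, with equality only if $D_h$ is a derivation.
\item If $\Hess w(L,L)=0$, then $[L,D_h]=0$ and the derivative of $h\mapsto D_h\in\operatorname{End}(\lien)$ in the direction $L$ is zero.
\end{enumerate}
\end{proposition}

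\begin{proof}
Let $x_1,\dots,x_m$ be a basis with structure constants $c_{ij}^k$. Call $d\in\R^m$ \emph{admissible} if $d_k\ge d_i+d_j$ whenever $c_{ij}^k\ne0$. Let $\lien^t$ be the span of the $x_i$ with $d_i\ge t$. Admissibility means that $[\lien^s,\lien^t]\subset\lien^{s+t}$. So it depends only on the filtration, as does the number $\sum(d_i-1)^2$.

We minimize this number over all bases and all admissible $d$. For each basis the admissible $d$ form a closed convex cone, and only finitely many cones occur. Hence the minimum is attained. Any two filtrations have a common adapted basis, so the minimizing filtration is unique by strict convexity. It is therefore stable under all automorphisms. For every basis adapted to it we have
\begin{equation}\label{variation}
\sum(d_i-1)e_i\ge0\quad\text{if $d+\varepsilon e$ is admissible for all small $\varepsilon>0$.}
\end{equation}
Taking $e=\pm d$ we get $\sum d_i^2=\sum d_i$.

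We show that all $d_i$ are positive. The $\lien^t$ are ideals, so $c_{ij}^k\ne0$ implies $d_k\ge\max(d_i,d_j)$. Hence the vector with entries $\max(d_i,0)$ is admissible, and minimality gives $d_i\ge0$. Suppose that the associated graded Lie algebra $\gr\lien$ contains an element $x\ne0$ of degree $0$, and set $E:=\ad x$. As $\gr\lien$ is nilpotent, $E$ is nilpotent and $x$ is not in its image. So $\gr\lien$ has a homogeneous Jordan basis for $E$ in which $x$ is a block of size one. Give the vectors $y,Ey,\dots,E^ry$ of each block the weights $-r,-r+2,\dots,r$. This defines the monodromy filtration of $E$, which is compatible with tensor products and with maps intertwining nilpotent operators \cite[1.6]{Deligne}. The bracket is such a map, since $E$ is a derivation. Thus these weights are admissible for $\gr\lien$. They remain so if we raise the weight of $x$ from $0$ to $1$, because $\ad x$ raises weights by $2$. Let $e$ be the resulting vector, and lift the basis to $\lien$. The structure constants with $d_k=d_i+d_j$ are those of $\gr\lien$, so $d+\varepsilon e$ is admissible for small $\varepsilon>0$. But $d$ is constant on each block, so $\sum(d_i-1)e_i=-1$. This contradicts \eqref{variation}.

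Set $w:=\int_0^\infty u_{\lien^t}\,dt$. This is a finite positive linear combination of functions $u_{\lie j}$, hence convex. In an adapted $h$-orthonormal basis we have $D_h=\operatorname{diag}(d_i)$. This gives (1), and (3) follows from \eqref{Ricci is gradient map}. If $\Hess w(L,L)=0$, then $L$ preserves each $\lien^t$ and its orthogonal complement. These complements are then constant along $(e^{sL})^*h$, and we have (4).

Finally, let $\varphi$ be an automorphism. Grade $\lien$ by the logarithms of the absolute values of the eigenvalues of $\varphi$. This is a Lie algebra grading, and the $\lien^t$ are graded subspaces. Choose a homogeneous adapted basis, with degrees $e_i$. Then \eqref{variation} applies to $\pm e$, and $w(\varphi^*h)-w(h)=\sum d_ie_i=\sum e_i=\log|\det\varphi|$.
\end{proof}

\section{Free actions of nilpotent groups}

We identify the Lie algebra of a group of isometries with the corresponding Lie algebra of Killing fields. Isometries act on vector fields by $\varphi_*$. We do not distinguish between symmetric $2$-tensors and symmetric endomorphisms. For a function $f$ we set
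\[
\Div_f:=e^f\circ\Div\circ\, e^{-f},\qquad \Delta_f:=\Div_f\nabla,\qquad \Ric^f:=\Ric+\nabla^2f.
\]

Let $N$ be a connected nilpotent Lie group acting freely, properly and isometrically on a Riemannian manifold $M$. Give $P:=M/N$ the quotient metric. Evaluation identifies $\lien$ with the vertical space at $x\in M$, so we obtain a map
\[
h\colon M\to\cH,\qquad h_x(U,U'):=g_x(U,U').
\]
The orbit $N\cdot x$ is isometric to $N$ with the left invariant metric $h_x$. We extend endomorphisms of $\lien$ to $T_xM$ by zero on the horizontal space. We write $u$, $w$ and $D$ for $u\circ h$, $w\circ h$ and $D_h$. The functions $u$ and $w$ are $N$-invariant.

For horizontal $X$ set $L_X:=dh(X)$. Then $\nabla_XU=L_XU+A_XU$ for $U\in\lien$, where $A_XU$ is horizontal, and $L_X$ is the shape operator of the orbit. Let $X_i$ be an orthonormal basis of the horizontal space at $x$, let $\gamma_i$ be the corresponding geodesics, and set $L_i:=L_{X_i}$. Let $\tau$ be the sum of the accelerations at $0$ of the curves $h\circ\gamma_i$. Define $\cA\ge0$ by $h(\cA U,U)=\sum_i|A_{X_i}U|^2$. The horizontal distribution is integrable if and only if $\cA=0$. In that case its leaves are totally geodesic, and $\tau$ is the tension field of the restriction of $h$ to a leaf.

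The following formulas are cases of those of O'Neill \cite[Chapter 9]{Besse}.

\begin{lemma}\label{ONeill}
\begin{enumerate}
\item The vertical part of $\Ric$ is $\Ric_h+\cA-\tau-L_{\nabla u}$.
\item If $\cA=0$, then $\Ric^u(X,X)=\Ric_P(X,X)-|L_X|^2$ for horizontal $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Along a horizontal geodesic with velocity $X$ each $U\in\lien$ is a Jacobi field. Differentiating $h(U,U)$ twice we obtain
\[
R(U,X,X,U)=|A_XU|^2-|L_XU|^2-h(\dot L_XU,U).
\]
Since $\tr L_X=X(u)$, the Gauss equation shows that the vertical directions contribute $\Ric_h+\sum L_i^2-L_{\nabla u}$ to the vertical part of $\Ric$. Adding the displayed terms for $X=X_i$ gives (1). Taking the trace over $U$ gives (2).
\end{proof}

\begin{lemma}\label{formulas}
\begin{enumerate}
\item Let $f$ be an $N$-invariant function on $M$ and let $\Phi$ be a function on $\cH$ which is invariant under inner automorphisms. Then
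\[
\Delta_f(\Phi\circ h)=\langle\nabla\Phi,\Ric_h+\cA-\Ric^f\rangle+\sum_i\Hess\Phi(L_i,L_i).
\]
\item Let $Y$ be a vector field such that $\delta U:=[U,Y]\in\lien$ for all $U\in\lien$, and let $\bar Y$ be its projection to $P$. Then
\[
\langle\tfrac12\cL_Yg,D\rangle=Y(w)+\tr\delta,\qquad \Div Y=\Div_P\bar Y+Y(u)+\tr\delta.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Delta_P(\Phi\circ h)=\langle\nabla\Phi,\tau\rangle+\sum\Hess\Phi(L_i,L_i)$. On $N$-invariant functions $\Delta_f=\Delta_P+\nabla u-\nabla f$, and the vertical part of $\nabla^2f$ is $L_{\nabla f}$. So (1) follows from Lemma~\ref{ONeill}(1). In (2), the map $\delta$ is a derivation. The vertical part of $\frac12\cL_Yg$ is $dh(Y)+\frac12(\delta+\delta^*)$ and the horizontal part is $\frac12\cL_{\bar Y}g_P$. Now use Proposition~\ref{weight}(2).
\end{proof}

\begin{example}\label{models}
(Compare \cite{LauretSol, LT}.) Let $N$, $D$, $\liea$ and $\cE$ be as in the introduction, and let $h\colon B\to\cE$ satisfy Theorem~\ref{intro structure}(1b). Set $P:=\liea\times B$ and $h_{(a,b)}:=(e^a)^*h(b)$. On $N\times P$ consider the metric $g=h_p+g_P$. The group $S=N\rtimes\liea$ acts isometrically, where $a'\cdot(n,a,b)=(e^{-a'}n,a+a',b)$. In the notation of the introduction, $g=s_{h(b)}+g_B$.

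We have $\cA=0$, $\tau=0$ and $\Ric_P(X,X)=-|X|^2+|L_X|^2$. By the Codazzi equation, $\Ric(X,U)=\pm\tr(L_X\ad U)$. This vanishes because the derivation $L_X$ preserves the lower central series. So Lemma~\ref{ONeill} gives $\Ric^u=D-g$. The generator $Y$ of the flow $(n,p)\mapsto(e^{tD}n,p)$ satisfies $\frac12\cL_Yg=D$. Hence \eqref{soliton} holds with $V=Y-\nabla u$.

If $B$ is a point, then $\nabla u\in\liea$ is constant and $\Ric+\Id=D-L_{\nabla u}$ is a derivation. Thus $s_h$ is a solvsoliton. In general, \eqref{Ricci is gradient map} gives $\langle D-\Id,L_X\rangle=0$, that is, $X(u)=\langle D,L_X\rangle$. So if $D\in\liea$, then $\nabla^2u=D$ and $g$ is Einstein.
\end{example}

\section{Proper cocompact actions}

Let $Q$ be a unimodular Lie group acting properly, isometrically and cocompactly on a connected Riemannian manifold $P$. Choose a compactly supported smooth $\chi\ge0$ with $\int_Q\chi(q\cdot p)\,dq=1$ for all $p$. For a continuous invariant function $\psi$ set $\mathcal I(\psi):=\int_P\chi\psi$. If $\psi\ge0$ and $\mathcal I(\psi)=0$, then $\psi=0$. For actions with one orbit type the next lemma is the modified Helmholtz decomposition of \cite{BLsym}.

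\begin{lemma}\label{Helmholtz}
Let $Z$ be a $Q$-invariant vector field on $P$.
\begin{enumerate}
\item $\mathcal I(\Div Z)=0$.
\item There is a smooth invariant function $v>0$ with $\Div(vZ-\nabla v)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\eta:=Z(\chi)$ satisfies $\int_Q\eta(q\cdot p)\,dq=0$ for all $p$. By unimodularity,
\[
-\mathcal I(\Div Z)=\int_P\int_Q\eta(p)\chi(q\cdot p)\,dq\,dp=\int_P\chi(p)\int_Q\eta(q\inv\cdot p)\,dq\,dp=0.
\]

For (2) let $\hat P$ be the orthonormal frame bundle with its standard metric and structure group $O$. All $Q$-isotropy groups in $\hat P$ equal the kernel of the action on $P$, so $\hat P/Q$ is a compact manifold. Let $\hat Z$ be the horizontal lift of $Z$. The operator $\Delta_{\hat P}-\hat Z-\Div Z$ induces an elliptic operator on $\hat P/Q$ which commutes with $O$. On a connected component it has a positive eigenfunction, by the Krein--Rutman theorem. Extend this function by zero and average over $O$. The fibers of $\hat P\to P$ are totally geodesic, so we obtain an invariant function $v>0$ on $P$ with $\Div(\nabla v-vZ)=\lambda v$. By (1), $\lambda=0$.
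\end{proof}

\begin{remark}\label{finite}
Let $\lie e$ be a real Lie algebra with radical $\lie r$ and nilradical $\lien$. Then $\lie e/\lien$ is reductive with center $\lie r/\lien$. The automorphisms of $\lie e$ permute the finitely many weights of $\lie r$ on $\lie e\otimes\C$, and the common kernel of these weights is $\lien$. Hence the automorphisms act on $\lie r/\lien$ through a finite group, and on $\lie e/\lien$ with determinant $\pm1$. In particular, the quotient of any Lie group by the nilradical of its identity component is unimodular.
\end{remark}

\section{Orbits of the nilradical}\label{section nilradical}

In this section $M$ is connected and satisfies \eqref{soliton}. Let $F\subset\Iso(M)$ be a closed subgroup with $M/F$ compact, so that $M$ is complete. Let $N$ be the nilradical of $F^0$. It is closed and normal in $F$. We assume that
\begin{equation}\label{normalized}
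\varphi_*V-V\in\lien\quad\text{for all }\varphi\in F.
\end{equation}
Then $\delta U:=[U,V]$ defines a derivation of $\lien$.

\begin{lemma}
The group $N$ is simply connected and acts freely.
\end{lemma}

\begin{proof}
The maximal compact subgroup $N_c$ of $N$ is a central torus, and it is normal in $F$. We have to show that $k:=\dim N_c$ is zero. The map $\varphi\mapsto\varphi_*V-V$ is a homomorphism $N_c\to\lien$, hence trivial. So $V$ is $N_c$-invariant. Let $e^{2u_c}$ be the Gram determinant of the Killing fields given by a basis of the integral lattice of $N_c$. It is $F$-invariant, so it attains a positive maximum. On the dense open set where $N_c$ acts freely we apply Lemma~\ref{formulas} to $N_c$, with $f=0$ and $\Phi=u$. Here $w=u$ and $D=\Id$. Together with \eqref{soliton} this gives $\Delta u_c+V(u_c)\ge k$. By continuity the inequality holds at the maximum, so $k=0$.
\end{proof}

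We now use the notation of Section~4. An element $\varphi\in F$ changes $u$ and $w$ by the same constant $-\log\bigl|\det(\varphi_*|_{\lien})\bigr|$. Thus $u-w$, $\nabla u$, $\nabla w$ and $D$ are $F$-invariant. By \eqref{normalized}, $V$ projects to an invariant field $\bar V$ on $P$. By Remark~\ref{finite} we may apply Lemma~\ref{Helmholtz} to $F/N$ and $Z=\bar V+\nabla u$. With the resulting function $v$ we set
\[
f:=u-\log v,\qquad Y:=V+\nabla f,\qquad T:=\tfrac12\cL_Yg=\Ric^f+g,
\]
and $\av(\psi):=\mathcal I(v\psi)/\mathcal I(v)$ for $F$-invariant functions $\psi$. Then $\Div_P(v\bar Y)=0$. By Lemma~\ref{formulas}(2),
\begin{equation}\label{constant divergence}
\Div_fY=\tr\delta,
\end{equation}
and $\Div_f\xi=v\inv\Div_P(v\bar\xi)$ for every $F$-invariant vector field $\xi$. Consequently,
\begin{equation}\label{averages}
\av(\Div_f\xi)=0\quad\text{and}\quad\av(Y(\psi))=0
\end{equation}
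for all $F$-invariant $\xi$ and $\psi$.

Let $R_f:=\tr\Ric^f+\Delta_ff$ be the weighted scalar curvature. It is $F$-invariant, and the contracted Bianchi identity takes the form
\begin{equation}\label{Bianchi}
\Div_f\Ric^f=\tfrac12dR_f.
\end{equation}

\begin{lemma}\label{three averages}
We have $\av|T|^2=\av(\tr T)=\av\langle T,D\rangle$.
\end{lemma}

\begin{proof}
Commuting derivatives gives $e^f\nabla_j(e^{-f}\nabla_iY_j)=\nabla_i\Div_fY+\Ric^f_{ij}Y_j$. The first term on the right is zero by \eqref{constant divergence}. Since $\Div_f\Div_f$ vanishes on skew tensors, we obtain
\[
\Div_f\Div_fT=\Div_f(\Ric^fY)=\langle\Ric^f,T\rangle+\tfrac12Y(R_f).
\]
Both $\Div_fT$ and $R_f$ are $F$-invariant. So \eqref{averages} gives $\av\langle T-g,T\rangle=0$, which is the first equality. Next, $\tr T=\Div Y=Y(f)+\tr\delta$, while $\langle T,D\rangle=Y(w)+\tr\delta$ by Lemma~\ref{formulas}(2). As $f-w$ is $F$-invariant, \eqref{averages} gives the second equality.
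\end{proof}

\begin{theorem}\label{nilradical}
Under the above assumptions the following hold.
\begin{enumerate}
\item The horizontal distribution of $M\to P$ is integrable.
\item $\Ric_h=D-\Id$. The endomorphisms $D$ and $L_X$ are derivations, $[D,L_X]=0$, and $D$ is constant along horizontal curves.
\item $\tau=0$ and $\Ric_P(X,X)=-|X|^2+|L_X|^2$.
\item $Y=V+\nabla u$ and $\frac12\cL_Yg=D$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\kappa$ be the common value in Lemma~\ref{three averages}. Since $|D|^2=\tr D=\sigma$, we have
\[
\av|T-D|^2=\sigma-\kappa,\qquad\av\langle\Ric^f,D\rangle=\kappa-\sigma.
\]
Add these equations and apply Lemma~\ref{formulas}(1) with $\Phi=w$. As $\av(\Delta_fw)=0$ by \eqref{averages}, we obtain
\begin{equation}\label{main identity}
\av\Bigl(|T-D|^2+\langle\Ric_h,D\rangle+\langle\cA,D\rangle+\sum_i\Hess w(L_i,L_i)\Bigr)=0.
\end{equation}
By Proposition~\ref{weight} all four terms are nonnegative, so all vanish. Thus $T=D$ and $\cA=0$. Moreover, $D$ is a derivation which commutes with every $L_X$ and is constant along horizontal curves. We now have $\Ric^f=D-g$. Hence $\langle\Ric^f,D\rangle=0$, and $\Delta_fw=0$.

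Next consider $\rho:=\frac18|\nu|^2+u-w$ on $\cH$. This function is invariant under all automorphisms, and its gradient is the shifted gradient map $\Ric_h+\Id-D$. The Hessians of $u$ and $w$ vanish on the $L_i$. So Lemmas~\ref{convex} and~\ref{formulas}(1) give
\[
\Delta_f(\rho\circ h)=|\Ric_h+\Id-D|^2+\tfrac12\sum_i|L_i\cdot\nu|^2.
\]
The left side has average zero, and (2) follows. By Proposition~\ref{weight}(2) we get $X(u-w)=\tr L_X-\tr(DL_X)=0$. Thus $u-w$ is constant.

It remains to show that $\psi:=f-w$ is constant. For a horizontal $N$-invariant field $X$ we have $DX=0$, and therefore $(\Div_fD)(X)=-\langle D,\nabla X\rangle=-X(w)$. Also $\Div_fg=-df$. Now \eqref{Bianchi} shows that $R_f-2\psi$ is constant. Since $\tr\Ric^f$ is constant and $\Delta_fw=0$, we get $\Delta_f\psi=2\psi+c$ with $c\in\R$. The function $\psi$ is $F$-invariant, so it has a maximum and a minimum. Evaluating there gives $2\max\psi+c\le0\le2\min\psi+c$. Hence $\psi$ is constant and $\nabla f=\nabla u$. This proves (4), and (3) follows from $\Ric^u=D-g$ and Lemma~\ref{ONeill}.
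\end{proof}

\section{Parallel vector fields}\label{section parallel}

In this section $M$ is simply connected and satisfies \eqref{soliton}. Let $G\subset\Iso(M)$ be a closed subgroup such that $M/G$ is compact and $\varphi_*V-V\in\lieg$ for all $\varphi\in G$. Since $\cL_Vg$ is invariant under all isometries, the last condition is automatic for $G=\Iso(M)$.

Let $\lie m+\liea_0+\lie u$ be a minimal parabolic subalgebra of the quotient of $\lieg$ by its radical. Here $\lie m$ is compact, $\liea_0$ is split and $\lie u$ is the nilradical. Let $\lief$ be its inverse image in $\lieg$, and let $F$ be the normalizer of $\lief$ in $G$. Minimal parabolic subalgebras are self-normalizing and form a single compact conjugacy class. So $F$ has Lie algebra $\lief$, and $G/F$ and $M/F$ are compact. Let $N$ be the nilradical of $F^0$. Then $\lien$ contains the nilradical of $\lieg$ and maps into $\lie u$.

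\begin{lemma}
After adding an element of $\lieg$ to $V$ we may assume \eqref{normalized}.
\end{lemma}

\begin{proof}
If $V\in\lieg$, replace it by $0$. Otherwise $\R V\oplus\lieg$ is a Lie algebra on which $G$ acts by automorphisms, and $\lieg$ is an ideal. Let $\hat{\lie r}$ be its radical and $\hat\lien$ its nilradical. A semisimple Lie algebra has no one-dimensional quotient, so the $G$-stable affine space $(V+\lieg)\cap\hat{\lie r}$ is not empty. By Remark~\ref{finite} its image in $\hat{\lie r}/\hat\lien$ contains a $G$-fixed point. Choose $V$ over this point. Then $\varphi_*V-V$ lies in $\hat\lien\cap\lieg$, which is a nilpotent ideal of $\lieg$.
\end{proof}

Thus Theorem~\ref{nilradical} applies. The manifold $P$ is complete and simply connected, so each horizontal leaf maps isometrically onto $P$. We fix one leaf and identify it with $P$. Then $M=N\times P$ and $g=h_p+g_P$. The map $h\colon P\to\cH$ is harmonic. So for every smooth function $\Phi$ on $\cH$ we have
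\begin{equation}\label{harmonic}
\Delta_P(\Phi\circ h)=\sum_i\Hess\Phi(L_i,L_i).
\end{equation}

Let $Q$ be the stabilizer of the leaf in $F$. Then $F=N\rtimes Q$, and $Q$ acts cocompactly on $P$. The derivation $D$ is constant on $P$, so it commutes with $Q$. The semisimple part of $\lieq\simeq\lief/\lien$ is compact. Hence, by Remark~\ref{finite}, $\lieq$ has a $Q$-invariant inner product. We fix an orthonormal basis $\xi_\alpha$. Every $\xi\in\lieq$ restricts to a Killing field of $P$, and on $P$ the Killing equation gives
\[
L_\xi=\tfrac12(E_\xi+E_\xi^*),\qquad\text{where }E_\xi:=\ad\xi|_{\lien}.
\]

\begin{lemma}\label{constant}
Let $\xi\in\lieq$.
\begin{enumerate}
\item The endomorphism $L_\xi$ is constant on $P$ and commutes with $L_X$ for all $X\in TP$. The endomorphism $E_\xi$ is normal.
\item There is a harmonic function $\theta_\xi$ on $P$, of the form $\Phi\circ h$, such that $d\theta_\xi(X)=\langle L_\xi,L_X\rangle$.
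\end{enumerate}
\end{lemma}

\begin{proof}
The function $\sum_\alpha|E_{\xi_\alpha}|_h^2$ is $Q$-invariant, so it attains a maximum. By \eqref{harmonic} and Lemma~\ref{convex} its Laplacian is $4\sum_{\alpha,i}|[L_i,E_{\xi_\alpha}]|^2$. By the maximum principle it is constant. Hence every $L_X$ commutes with $E_\xi$, and then also with $E_\xi^*$. The derivative of $E_\xi^*$ in the direction $X$ is $2[E_\xi^*,L_X]=0$. Taking $X=\xi$ we see that $E_\xi$ is normal. This proves (1).

Let $\lien_\lambda$ be the eigenspaces of $L_\xi$ and set $\theta_\xi:=\sum_\lambda\lambda\,u_{\lien_\lambda}\circ h$. The $\lien_\lambda$ are orthogonal for every $h_p$ and stable under every $L_X$. So (2) follows from Lemma~\ref{convex}(2) and \eqref{harmonic}.
\end{proof}

\begin{proposition}\label{parallel}
Every $\xi\in\lieq$ is parallel on $P$, and $\xi=\nabla\theta_\xi$ there. In other words, $\langle L_\xi,L_X\rangle=g_P(\xi,X)$ for all $X\in TP$.
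\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{gradient estimate}
|\nabla\theta_\xi|\le|L_\xi|.
\end{equation}
The function $|\nabla\theta_\xi|^2(p)-|L_\xi|^2$ is continuous and $Q$-invariant on the product of $P$ with the unit sphere of $\lieq$. So it attains its maximum at some $(p,\xi)$. Suppose that the maximum is positive, and set $X:=\nabla\theta_\xi(p)$. Then $|X|>|L_\xi|$ and
\[
|X|^2=\langle L_\xi,L_X\rangle\le|L_\xi|\,|L_X|.
\]
Hence $|L_X|>|X|$, and $\Ric_P(X,X)>0$ by Theorem~\ref{nilradical}(3). Since $\theta_\xi$ is harmonic, Bochner's formula gives $\Delta_P|\nabla\theta_\xi|^2>0$ at $p$. But $|L_\xi|$ is constant on $P$, so $p$ is a maximum of $|\nabla\theta_\xi|^2$. This contradiction proves \eqref{gradient estimate}.

It follows that
\begin{equation}\label{Cauchy Schwarz}
|L_\xi|^2=g_P(\nabla\theta_\xi,\xi)\le|L_\xi|\,|\xi|.
\end{equation}
Thus $\Ric_P(\xi,\xi)=-|\xi|^2+|L_\xi|^2\le0$. Bochner's formula for Killing fields reads $\frac12\Delta_P|\xi|^2=|\nabla\xi|^2-\Ric_P(\xi,\xi)$. So the invariant function $\sum|\xi_\alpha|^2$ is subharmonic, hence constant, and all $\xi$ are parallel. Then $\Ric_P(\xi,\xi)=0$, that is, $|\xi|=|L_\xi|$. Now \eqref{gradient estimate} and the equality in \eqref{Cauchy Schwarz} give $|\xi-\nabla\theta_\xi|^2\le0$.
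\end{proof}

Set $\liea:=\{L_\xi;\ \xi\in\lieq\}$. This is a commutative Lie algebra of derivations which commute with $D$. Let $S$ and $\cE$ be the corresponding group and symmetric space.

\begin{theorem}\label{structure}
There are a complete Riemannian manifold $B$ and a map $h\colon B\to\cE$ such that $M=S\times B$ and $g=s_{h(b)}+g_B$. The map $h$ is harmonic, $dh$ is orthogonal to $\liea$, and $\Ric_B=-g_B+h^*g_{\cE}$. The group $G^0$ acts on the factor $S$ only, and it is transitive there.
\end{theorem}

\begin{proof}
By Proposition~\ref{parallel}, $\xi|_P\mapsto L_\xi$ identifies a space of parallel vector fields isometrically with $\liea$. By de Rham's theorem $P=\liea\times B$. As $L_\xi$ is constant, $h_{(a,b)}=(e^a)^*h_{(0,b)}$. Set $h(b):=h_{(0,b)}$. Then $g$ has the form given in Example~\ref{models}. The assertions about $h$ follow from Theorem~\ref{nilradical} and Proposition~\ref{parallel}. The fibers $S\times\{b\}$ are the $F^0$-orbits.

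For $\eta\in\lieg$ let $\eta^\top$ be the part of $\eta|_P$ tangent to $P$. It is a Killing field, because $P$ is totally geodesic. For $\xi\in\lieq$ we have $[\xi,\eta]^\top=[\xi,\eta^\top]$. Since $\xi$ is parallel on $P$, the Jacobi equation gives
\[
[\xi,[\xi,\eta]]^\top=\nabla_\xi\nabla_\xi\eta^\top=0.
\]
Choose $\xi\in\lieq$ congruent modulo $\lien$ to a lift of a regular element of $\liea_0$. As $\lien$ maps into $\lie u$, the operator $\ad\xi$ is invertible on $\lieg/\lief$. So $\lieg=\lief+(\ad\xi)^2\lieg$. Hence $\lieg$ is tangent to the fibers along $P$, and by $N$-invariance everywhere. Thus $G^0$ preserves each fiber. It then permutes the orthogonal leaves $\{s\}\times B$, so it acts on the first factor only.
\end{proof}

\begin{proposition}\label{Einstein fibers}
If $M$ is Einstein with $\Ric=-g$ and $G=\Iso(M)$, then $D\in\liea$. Hence the fibers satisfy $\Ric=-s_{h(b)}$.
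\end{proposition}

\begin{proof}
Take $V=0$. By Theorem~\ref{nilradical}(4), $\nabla^2u=D$. So $\nabla u$ is parallel on $P$ and $L_{\nabla u}=D$. If $\psi_t$ is the flow of $\nabla u$ on $P$, then the maps $(n,p)\mapsto(e^{-tD}n,\psi_tp)$ are isometries. They normalize $N$ and commute with $Q$, so they normalize $\lief$. They also preserve the leaf $P$. Hence they lie in $Q$, and $D\in\liea$. Now apply Example~\ref{models}.
\end{proof}

This completes the proof of Theorem~\ref{intro structure}. As in the introduction, Einstein refers there to the case $V=0$.

\section{Global slices}

We no longer assume that $M$ is simply connected.

\begin{theorem}\label{splitting}
Let $M$ be a connected manifold satisfying \eqref{soliton} on which $\Iso(M)^0$ acts cocompactly. Then $M$ is the Riemannian product of a solvsoliton $S$ and a compact manifold $B_0$ with $\Ric_{B_0}=-g_{B_0}$. A connected Lie group which acts properly, isometrically and cocompactly on $M$ acts trivially on $B_0$ and transitively on $S$, with maximal compact isotropy groups.
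\end{theorem}

\begin{proof}
Let $\tilde M$ be the universal cover and $\Gamma$ the deck group. Let $G$ be the group of all lifts of elements of $\Iso(M)^0$. It is closed and cocompact, $G=G^0\Gamma$, and $\lieg$ consists of the lifts of all Killing fields of $M$. So Section~\ref{section parallel} applies to $G$ and the lift of $V$. The group $\Gamma$ fixes $V$ and every element of $\lieg$. In particular, $\Gamma\subset F$ and $\Gamma$ fixes $Y=V+\nabla u$.

Let $\gamma\in\Gamma$ and write $\gamma=nq$ with $n=\exp U\in N$ and $q\in Q$. We claim that $U=0$. On $\lief$ we have $q_*=n_*\inv$. Since $q_*$ commutes with $D$, so does $\ad U$. Hence $\ad(DU)=0$ on $\lien$. The invertible derivation $D$ preserves the center of $\lien$, so $U$ is central in $\lien$. Therefore $q$ centralizes $N$, and $\gamma$ acts on $N\times P$ by $(n',p)\mapsto(nn',q\cdot p)$. For $\xi\in\lieq$ we have $\xi\pm[U,\xi]=n_*\inv\xi=q_*\xi\in\lieq$, so $[U,\xi]=0$. Thus $|U|$ is invariant under the cocompact group $F^0\Gamma$ and attains a maximum.

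The field $Y$ preserves the vertical distribution. It also preserves the horizontal one, since $\cL_Yg=2D$ has no mixed part. So $Y$ is the sum of a field on $N$ and a field on $P$. As $\gamma$ fixes $Y$, so does $n$. But $n_*Y=Y\pm[U,Y]$, and hence $[U,Y]=0$. It follows that $Y(|U|^2)=2g(DU,U)$. At a maximum of $|U|$ this forces $U=0$, as claimed.

So $\Gamma\subset Q$ acts trivially on $\lien$, and $h\colon P\to\cH$ is $\Gamma$-invariant. The functions $\theta_\xi$ are then $\Gamma$-invariant too. They give affine coordinates on the factor $\liea$ of $P$. Hence $\Gamma$ acts on $\tilde M=S\times B$ through the second factor only, and $B_0:=B/\Gamma=\tilde M/G$ is a compact manifold. For each $U\in\lien$ the function $h(U,U)$ is subharmonic on $B_0$, by Lemma~\ref{convex} and harmonicity of $h$. So $h$ is constant on $B$. Thus $M=S\times B_0$ is a Riemannian product and $\Ric_{B_0}=-g_{B_0}$.

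Now let $H$ be a connected group as in the statement, with maximal compact subgroup $K$. By Theorem~\ref{structure} it acts on $S$ only, and this action is proper and cocompact. By \cite{Abels}, $S\simeq H\times^KS'$ for a compact manifold $S'$ without boundary. Since $S$ and $H/K$ are contractible, so is $S'$. Hence $S'$ is a point.
\end{proof}

\begin{remark}
If $M$ is homogeneous, then $B_0$ is a point. So $M$ is a solvsoliton and is diffeomorphic to $\R^n$. This recovers the Alekseevskii conjecture, first proved in \cite{BLsym}.
\end{remark}

\section{Universal covers and bounded domains}

\begin{corollary}\label{cover}
Let $M$ be the universal cover of a compact manifold with $\Ric=-g$. Then $M$ is the Riemannian product of a symmetric space of noncompact type and a manifold with discrete isometry group.
\end{corollary}

\begin{proof}
The group $G:=\Iso(M)$ contains a cocompact lattice, so it is unimodular. First apply Theorem~\ref{nilradical} with $F=G$ and $V=0$. By Remark~\ref{finite}, $G$ acts on its nilradical $\lien$ with determinant $\pm1$. So $u$ is invariant and has a critical point. There $D=L_{\nabla u}=0$. Hence $\lien=0$ and $\lieg$ is semisimple.

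Now apply Section~\ref{section parallel}, where $\lief=\lie m+\liea_0+\lie u$ and $\lien=\lie u$. If $\xi\in\lieq$ is congruent modulo $\lien$ to an element of $\lie m$, then $E_\xi$ has imaginary eigenvalues. It is normal by Lemma~\ref{constant}, so $L_\xi=0$. Thus $\dim S\le\dim\liea_0+\dim\lie u$. The right side is the codimension of a maximal compactly embedded subalgebra of $\lieg$. The isotropy algebra of the transitive action of $G^0$ on $S$ is compactly embedded, so it is maximal. Hence $S$ is the symmetric space of noncompact type associated with $\lieg$.

All $G^0$-invariant metrics on $S$ have the same Ricci tensor. By Proposition~\ref{Einstein fibers}, $s_{h(b)}$ is therefore independent of $b$, and $M=S\times B$ is a Riemannian product. Since $G^0$ acts trivially on $B$, the group $\Iso(B)$ is discrete.
\end{proof}

\begin{corollary}\label{Kaehler}
Let $Z$ be a connected complex manifold with a complete K\"ahler--Einstein metric of negative scalar curvature. Suppose that a connected group of biholomorphisms acts cocompactly. Then $Z$ is biholomorphic and isometric to the product of a contractible homogeneous K\"ahler--Einstein manifold and a compact one.
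\end{corollary}

\begin{proof}
By the Schwarz lemma for volume forms \cite{MokYau}, the metric is invariant under all biholomorphisms. So $\operatorname{Aut}(Z)^0$ is a closed subgroup of $\Iso(Z)$. By Theorem~\ref{splitting}, $Z=S\times B_0$ and $\operatorname{Aut}(Z)^0$ is transitive on $S$. If $X$ and $X'$ are tangent to different factors, then $R(X,X')=0$. So the Ricci form, and hence the K\"ahler form, vanishes on $(X,X')$. Thus the complex structure preserves both factors. As it is parallel, the product is holomorphic.
\end{proof}

\begin{corollary}\label{domain}
A bounded domain $\Omega\subset\C^n$ on which a connected group of biholomorphisms acts cocompactly is homogeneous.
\end{corollary}

\begin{proof}
The Bergman metric has a cocompact group of isometries, so it is complete. Hence $\Omega$ is a domain of holomorphy \cite{Bremermann}. A bounded domain of holomorphy carries a complete K\"ahler--Einstein metric of negative scalar curvature \cite{MokYau}. The compact factor in Corollary~\ref{Kaehler} is a compact connected complex submanifold of $\C^n$, hence a point.
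\end{proof}

\end{document}
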